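\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\pr}{\operatorname{Pr}}
\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hq}{\mathcal H^q}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\del}{\delta}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}

\begin{document}

\title{A short proof of the critical exponent bound for the
homological dimension of Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short, self-contained proof of Kapovich's theorem that the
virtual homological dimension of a Kleinian group, relative to its
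cusps of rank $\ge 2$, exceeds the critical exponent by at most one.
As an application of the method, we obtain the same bound for the
cohomological dimension, with no finiteness assumptions.
\end{abstract}

\section{Introduction}

A discrete group of hyperbolic isometries whose orbits grow slowly
cannot have homology in high degrees, apart from what its cusps
contribute. Kapovich \cite{Kapovich} turned this principle into a
sharp inequality. The purpose of this paper is to derive his
inequality directly from textbook material.

Let $\Ga\subset\Isom(\HH^n)$ be a Kleinian group, that is, a discrete
subgroup, and let $\del(\Ga)$ be its critical exponent. Choose one
subgroup from each conjugacy class of maximal virtually abelian
subgroups of $\Ga$ containing $\Z^2$, and call the resulting
collection $\Pi$. For a commutative unital ring $R$, write
$vhd_R(\Ga,\Pi)$ and $vcd_R(\Ga,\Pi)$ for the virtual homological and
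cohomological dimensions of the pair. The definitions are recalled in
Section \ref{prelim}. The group $\Ga$ may be infinitely generated and
$\Pi$ may be infinite.

\begin{thm}[Kapovich \cite{Kapovich}]\label{main}
Every virtually torsion-free Kleinian group $\Ga$ satisfies
$$
vhd_R(\Ga,\Pi)-1\le\del(\Ga).
$$
\end{thm}

The same ingredients, together with a telescoping sum, give more.

\begin{thm}\label{cd}
Every virtually torsion-free Kleinian group $\Ga$ satisfies
$$
vcd_R(\Ga,\Pi)-1\le\del(\Ga).
$$
\end{thm}

\begin{cor}\label{free}
A torsion-free Kleinian group with $\del(\Ga)<1$ is free.
\end{cor}

For finitely generated groups, Theorem \ref{cd} is the first part of
\cite[Conjecture 1.4]{Kapovich}; we do not address the second part,
which concerns equality. The inequality was known for pairs of finite
type \cite{Kapovich} and under a growth condition on a conformal
density \cite{CMW}. To our knowledge the general case is new.
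Corollary \ref{free} is due to Kapovich for groups of type $FP_2$, to
Liu and Wang \cite{LW} for finitely generated groups (see also
\cite{Hou}), and to Pankka and Souto \cite{PS} when the whole limit
set has Hausdorff dimension less than $1$.

We keep Kapovich's strategy, which is to shrink a cycle and then show
that small cycles are trivial. In \cite{Kapovich} it is carried out in
three parts. Volume is contracted by the natural map of Besson,
Courtois and Gallot \cite{BCG}. Relative cycles are coned off to
locally finite cycles of finite volume, and a Lipschitz bound keeps
their ends in the cusps. Finally, a relative form of Gromov's
vanishing theorem \cite[5.38]{Gromov} is proved, by means of a cover
adapted to the injectivity radius, a partition of unity, a map to the
nerve with a controlled homotopy inverse, and the Federer--Fleming
deformation lemma.

Connell, McReynolds and Wang \cite{CMW} simplified the first part by
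replacing the natural map with a gradient flow. They still rely on the
Lipschitz bound in the cusps and on Gromov's theorem, which they prove
in an appendix. Section \ref{flow} is their construction, with a
convergent Poincar\'e series in place of the Patterson--Sullivan
measure, and the second estimate of Corollary \ref{sweep} is a form of
their linear isoperimetric inequality.

Our contribution concerns the other two parts. The second one
disappears: we make the boundary of the cycle small at the outset and
then hold it fixed, so all chains are finite and it does not matter
what the flow does to the cusps. The third is replaced by one random
choice of radii at a single scale, with no nerve, partition of unity
or deformation lemma. Cutting along generic spheres goes back to
Szpilrajn's inequality between topological and Hausdorff dimension
\cite[Chapter VII]{HW}; see \cite{Papasoglu} for a quantitative
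relative. Carving a space into successive balls of independent random
radii is a standard device in computer science, see for instance
\cite{Bartal}.

\medskip
{\em Sketch of the proof of Theorem \ref{main}.} Let $\zeta$ be a
relative $q$-cycle in $\HH^n/\Ga$, where $q>\del(\Ga)+1$. Slide
$\partial\zeta$ down the cusps until its volume is small. Then apply
the flow to $\zeta$ and attach the cylinder swept out by
$\partial\zeta$. The result is a homologous cycle of small volume with
the same boundary. Next, cover the thick part by a sequence of small
balls with random radii, and label each point by the first ball that
contains it. With positive probability no point of the cycle lies on
$q$ of the bounding spheres, so locally the cycle carries at most $q$
labels. After subdivision, each of its simplices has two vertices with
the same label, and this forces the class to vanish.

\section{Preliminaries}\label{prelim}

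\subsection{Geometric preliminaries}

Fix $o\in\HH^n$. The {\em critical exponent} $\del(\Ga)$ is the
infimum of the numbers $s>0$ for which
$\sum_{\ga\in\Ga}e^{-sd(o,\ga o)}$ converges.

The virtual dimensions of $(\Ga,\Pi)$ are by definition the dimensions
of $(\Ga',\Pi')$. Here $\Ga'\subset\Ga$ is torsion-free of finite
index, and $\Pi'$ represents the $\Ga'$-conjugacy classes of
intersections of $\Ga'$ with conjugates of members of $\Pi$. Thus
$\Pi'$ is the collection that the Introduction attaches to $\Ga'$.
Since $\del(\Ga')\le\del(\Ga)$, {\em we assume from now on that $\Ga$
is torsion-free}. Put $M=\HH^n/\Ga$. The preimage in $\HH^n$ of a set
$A\subset M$ is denoted by $\tilde A$.

\medskip
{\bf Elementary subgroups.} We use the following classical facts, see
\cite{Bowditch, Ratcliffe}. A subgroup of $\Ga$ is {\em elementary} if
it is virtually abelian. Each nontrivial elementary subgroup lies in a
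unique maximal one, $E$, which equals its own normalizer. Either $E$
is {\em hyperbolic}, that is, infinite cyclic and translating along an
axis, or it is {\em parabolic}. In the latter case, in suitable upper
half-space coordinates $(w,y)\in\R^{n-1}\times(0,\infty)$, it
preserves $y$ and acts on $w$ by Euclidean isometries. By Bieberbach's
theorem it then acts cocompactly on an affine subspace of $\R^{n-1}$,
and it is infinite cyclic unless it contains $\Z^2$. The Margulis
lemma provides $\mu_n>0$ such that, for each $x\in\HH^n$, the elements
of $\Ga$ that move $x$ by less than $\mu_n$ generate an elementary
subgroup.

For parabolic $E$, in the above coordinates, set
$$
h_t(w,y)=(w,y+t),\qquad t\ge0.
$$
This map commutes with $E$ and multiplies the hyperbolic length of
every tangent vector by $y/(y+t)$. The factor is at most $1$, and it
tends to $0$ uniformly on compact sets as $t\to\infty$.

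\medskip
{\bf The thin part.} Put $\eps=\mu_n/2$. For a maximal elementary
subgroup $E$, consider the open set
$$
\tilde T_E=\{x\in\HH^n:\ d(x,\ga x)<\eps
\hbox{ for some }\ga\in E\setminus\{1\}\}.
$$
Let $\tilde T$ be the union of these sets, and let $T=\tilde T/\Ga$.

\begin{lem}\label{thin}
If $E\ne E'$, then $d(\tilde T_E,\tilde T_{E'})\ge\eps/2$. Each
$\tilde T_E$ is empty or contractible, and it is nonempty if $E$ is
parabolic.
\end{lem}

\begin{proof}
Suppose that $x\in\tilde T_E$ is at distance less than $\eps/2$ from
$\tilde T_{E'}$. Then both groups contain nontrivial elements moving
$x$ by less than $2\eps=\mu_n$, so $E=E'$.

If $E$ is hyperbolic, then $\tilde T_E$ is a union of convex sets
containing the axis, so it is empty or star-shaped. If $E$ is
parabolic, then $h_t$ maps $\tilde T_E$ into itself, and for large $t$
it maps any given compact subset of $\HH^n$ into $\tilde T_E$. A
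sphere in $\tilde T_E$ bounds a disk in $\HH^n$, and applying $h_t$ to
this disk shows that the sphere is null-homotopic in $\tilde T_E$.
\end{proof}

Thus the components of $T$ are the aspherical manifolds
$\tilde T_E/E$. Let $P\subset T$ be the union of those for which $E$
is not cyclic. It has exactly one component for each member of $\Pi$.
The maps $h_t$ descend to a smooth homotopy $h_t:P\to P$ starting at
the identity.

\subsection{Algebraic preliminaries}

For $B\subset A\subset M$, the singular chains $C_*(\tilde A,\tilde B)$
with coefficients in $R$ form a complex of free $R\Ga$-modules. Given
an $R\Ga$-module $V$, the functors $-\otimes_{R\Ga}V$ and
$\operatorname{Hom}_{R\Ga}(-,V)$ produce the groups $H_*(A,B;V)$ and
$H^*(A,B;V)$. Recall that a map of nonnegatively graded complexes of
free $R\Ga$-modules which is an isomorphism on homology is a chain
homotopy equivalence \cite[I.8.4]{Brown}. We call such a map an {\em
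equivalence}. It induces isomorphisms on homology and cohomology with
coefficients in any $V$.

By Lemma \ref{thin}, $(M,P)$ is an Eilenberg--MacLane pair for
$(\Ga,\Pi)$, so \cite{BE}
$$
H_*(\Ga,\Pi;V)=H_*(M,P;V),\qquad H^*(\Ga,\Pi;V)=H^*(M,P;V).
$$
When $\Pi$ is empty these are the absolute groups. The dimension
$hd_R(\Ga,\Pi)$, respectively $cd_R(\Ga,\Pi)$, is the supremum of the
degrees in which the homology, respectively cohomology, is nonzero for
some $V$.

The components of $T\setminus P$ are homotopy circles. Hence the exact
sequences of the triple $(M,T,P)$ show that, for $q\ge2$,
\begin{equation}\label{PT}
\begin{aligned}
H_q(M,P;V)&\to H_q(M,T;V)\quad\hbox{is injective},\\
H^q(M,T;V)&\to H^q(M,P;V)\quad\hbox{is surjective}.
\end{aligned}
\end{equation}

Classes in $H_*(M,P;V)$ can be represented by smooth singular chains.
The volume $\Vol(\si)$ of a smooth simplex is the integral of its
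Jacobian, and $|\si|$ is its image. For a chain $\zeta$, we let
$\Vol(\zeta)$ be the sum of the volumes of the finitely many simplices
of $M$ that occur in it, regardless of their coefficients. We write
$\Hq$ for the $q$-dimensional Hausdorff measure on $M$. By the area
formula, the $\Hq$-measure of the image of a smooth map from a
$q$-dimensional domain is at most the integral of its Jacobian.

\section{A flow which contracts volumes}\label{flow}

For the rest of the paper, fix an integer $q>\del(\Ga)+1$. In
particular, $q\ge2$. Choose $s$ with $\del(\Ga)<s<q-1$, and put
$c=q-1-s>0$.

\begin{lem}[cf.\ \cite{CMW}]\label{contract}
There is a smooth vector field $\xi$ on $M$ with $|\xi|\le1$ whose
flow $\phi_t$ satisfies
$$
|d\phi_t(v_1)\wedge\dots\wedge d\phi_t(v_q)|\le
e^{-ct}\,|v_1\wedge\dots\wedge v_q|
$$
for all $t\ge0$ and all tangent vectors $v_1,\dots,v_q$ at a common
point.
\end{lem}

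\begin{proof}
Let $g$ be the hyperbolic metric. For $p\in\HH^n$, the function
$\rho=\cosh d(\cdot,p)$ satisfies $|d\rho|\le\rho$ and
$\Hess\rho=\rho g$. Therefore
$$
|d(\rho^{-s})|\le s\rho^{-s},\qquad
\Hess(\rho^{-s})=s\rho^{-s}
\Bigl((s+1)\frac{d\rho\otimes d\rho}{\rho^2}-g\Bigr).
$$
The trace of this Hessian on any $q$-plane is at most
$s\rho^{-s}(s+1-q)=-cs\rho^{-s}$. The same two properties of $\rho$
bound each higher covariant derivative of $\rho^{-s}$ by a constant
times $\rho^{-s}$. Since $s>\del(\Ga)$, the series
$$
u(x)=\sum_{\ga\in\Ga}\bigl(\cosh d(x,\ga o)\bigr)^{-s}
$$
therefore converges locally uniformly with all its derivatives. It
defines a positive function on $M$ such that $|du|\le su$ and
$\Hess u$ has trace at most $-csu$ on every $q$-plane.

Put $f=s^{-1}\log u$ and $\xi=\nabla f$. Then $|\xi|\le1$, so the flow
is complete, and
$$
\Hess f=\frac{\Hess u}{su}-s\,df\otimes df
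$$
has trace at most $-c$ on every $q$-plane. The vectors
$v_i(t)=d\phi_t(v_i)$ have covariant derivatives $\nabla_{v_i(t)}\xi$.
So, if they are independent, the derivative of
$\log|v_1(t)\wedge\dots\wedge v_q(t)|$ is the trace of $\Hess f$ on
their span. Integrating in $t$ proves the lemma.
\end{proof}

\begin{cor}\label{sweep}
Let $\si$ be a smooth $q$-simplex and $\tau$ a smooth $(q-1)$-simplex
in $M$. Then for every $a\ge0$,
$$
\Hq(\phi_a|\si|)\le e^{-ca}\Vol(\si),\qquad
\Hq\Bigl(\bigcup_{t\ge a}\phi_t|\tau|\Bigr)\le
\frac{e^{-ca}}{c}\Vol(\tau).
$$
\end{cor}

\begin{proof}
The first inequality is immediate. The partial derivatives of
$(x,t)\mapsto\phi_t(\tau(x))$ are the images under $d\phi_t$ of the
partial derivatives of $\tau$ and of the vector $\xi(\tau(x))$. Hence
the Jacobian of this map is at most $e^{-ct}$ times that of $\tau$.
Integrate over $t\ge a$.
\end{proof}

\section{Vanishing of relative classes carried by small sets}

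The next statement is our form of Gromov's vanishing theorem.

\begin{prop}\label{small}
There is $\theta=\theta(n,q)>0$ such that, for every $A\subset M$ with
$\Hq(A)<\theta$ and every $R\Ga$-module $V$, the inclusion
$(A\cup T,T)\to(M,T)$ induces the zero map on $H_q(\,\cdot\,;V)$ and
on $H^q(\,\cdot\,;V)$.
\end{prop}

\begin{proof}
Put $r=\eps/10$. In the set $\{x\in M: d(x,T)\ge2r\}$, which is all of
$M$ if $T$ is empty, choose a maximal family $p_1,p_2,\dots$ of points
at mutual distances $\ge r$. Since $p_i\notin T$, distinct lifts of
$p_i$ are at least $10r$ apart. Comparing volumes in $\HH^n$, we find
$N=N(n)\ge 1$ such that no ball of radius $3r$ in $M$ contains more
than $N$ of the points $p_i$.

Choose $\theta$ so small that $\Hq(A)<\theta$ guarantees a countable
cover of $A$ by nonempty sets $A_j$ whose diameters $d_j$ satisfy
\begin{equation}\label{cover}
\sum_j(Nd_j/r)^q<1.
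\end{equation}

\smallskip
{\bf Step 1.} {\em There are radii $r_i\in[r,2r]$ such that each
$x\in A$ satisfies $d(x,p_i)=r_i$ for at most $q-1$ indices $i$.}

Pick the $r_i$ independently and uniformly in $[r,2r]$. Let $J_{ij}$
be the smallest closed interval containing the values of
$d(\cdot,p_i)$ on $A_j$. Its length is at most $d_j<r$. For fixed $j$,
at most $N$ of these intervals meet $[r,2r]$, and the events
$r_i\in J_{ij}$ are independent, each of probability at most $d_j/r$.
So the probability that at least $q$ of them occur is at most
$(Nd_j/r)^q$. By (\ref{cover}), for some choice of radii this happens
for no $j$.

\smallskip
{\bf Step 2.} Let $S_0$ be the set of components of $\tilde T$, and
let $S$ be the disjoint union of $S_0$ and the set of all lifts of the
points $p_i$. {\em There is an equivariant map $\la:\HH^n\to S$ which
sends each point of $\tilde T$ to its component, and which takes at
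most $q$ values near each point of $\tilde A$.}

Around each lift of $p_i$ draw the open ball of radius $r_i$, and call
$i$ its index. These balls form a locally finite family and avoid
$\tilde T$. Two balls with the same index have disjoint closures. If
$x$ lies in some ball, let $\la(x)$ be the center of the ball of least
index containing $x$. Otherwise $d(x,\tilde T)<2r$, by maximality of
the family $\{p_i\}$. In that case let $\la(x)$ be the component of
$\tilde T$ at distance less than $2r$ from $x$. It is unique by Lemma
\ref{thin}, because $4r<\eps/2$.

By Step 1, a point $x\in\tilde A$ lies on the boundary of at most
$q-1$ balls. Call them exceptional. All points close enough to $x$ lie
in the same non-exceptional balls as $x$. So the value of $\la$ at
such a point is either $\la(x)$ or the center of an exceptional ball.

\smallskip
{\bf Step 3.} {\em The inclusion induces the zero maps.}

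Let $\Sigma$ be the simplicial complex whose simplices are all the
nonempty finite subsets of $S$. Let $D_*$ be the complex of oriented
simplicial $R$-chains of $\Sigma$ modulo the discrete subcomplex
$S_0$. As usual, $[s_0,\dots,s_k]=0$ if two of the entries coincide.

The $R\Ga$-modules $D_k$ are free. Indeed, suppose that $\ga$
preserves a simplex which is not a vertex in $S_0$. Then a positive
power of $\ga$ fixes a point of $\HH^n$ or lies in two distinct
maximal elementary subgroups. That power is trivial, and hence so is
$\ga$.

Send a singular simplex with vertices $x_0,\dots,x_k$ to
$[\la(x_0),\dots,\la(x_k)]$. This defines an equivariant chain map
$$
\la_\#:C_*(\HH^n,\tilde T)\to D_*.
$$
Since $\HH^n$, $\Sigma$ and the components of $\tilde T$ are all
contractible, the five lemma shows that $\la_\#$ is an equivalence.

Let $C'_*\subset C_*(\tilde A\cup\tilde T,\tilde T)$ be the free
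subcomplex spanned by the simplices on whose images $\la$ takes at
most $q$ values. By Step 2 and the theorem on small simplices
\cite[Proposition 2.21]{Hatcher}, this inclusion is an equivalence as
well. The composition
$$
C'_*\ \xrightarrow{\ \simeq\ }\ C_*(\tilde A\cup\tilde T,\tilde T)
\ \longrightarrow\ C_*(\HH^n,\tilde T)\ \xrightarrow{\ \simeq\ }\ D_*
$$
is zero in degree $q$, because a $q$-simplex has $q+1$ vertices. So
the middle arrow induces zero on homology and cohomology in degree
$q$, with any coefficients.
\end{proof}

\section{Proof of Theorem \ref{main}}

We have to show that $H_q(M,P;V)=0$ for every $R\Ga$-module $V$.
Represent a given class by a smooth chain $\zeta$ with $\partial\zeta$
in $P$. The cylinder swept out by $\partial\zeta$ under the homotopy
$h_t$ lies in $P$. Adding it to $\zeta$ preserves the class and
replaces the boundary by $h_t(\partial\zeta)$, whose volume tends to
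$0$ as $t\to\infty$. We may therefore assume that
$$
\Vol(\partial\zeta)<c\theta/2.
$$

Let $\pr_t$ be the prism operator of the flow $\phi$ over the time
interval $[0,t]$, so that on chains
\begin{equation}\label{prism}
\partial\pr_t+\pr_t\partial=\phi_t-\mathrm{id}.
\end{equation}
The chain
$$
\zeta'=\phi_t(\zeta)-\pr_t(\partial\zeta)=\zeta+\partial\pr_t(\zeta)
$$
has the same boundary and the same class as $\zeta$. Let $A$ be the
union of the images of its simplices. By Corollary \ref{sweep},
$$
\Hq(A)\le e^{-ct}\Vol(\zeta)+c^{-1}\Vol(\partial\zeta)<\theta
$$
once $t$ is large. As $\zeta'$ is a relative cycle of $(A\cup T,T)$,
Proposition \ref{small} shows that its class in $H_q(M,T;V)$ is zero.
By (\ref{PT}), its class in $H_q(M,P;V)$ is zero too. Since $q$ was an
arbitrary integer greater than $\del(\Ga)+1$, the theorem follows.
\qed

\section{Application to cohomological dimension}

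For cohomology we must treat infinitely many simplices at once, so we
let each of them flow for its own length of time.

\begin{proof}[Proof of Theorem \ref{cd}]
We show that $H^q(M,P;V)=0$. Each component $P_i$ of $P$ contains a
closed flat manifold $F_i$ whose inclusion is a homotopy equivalence:
place the affine subspace given by Bieberbach's theorem at a large
height $y$, and pass to the quotient. By Lemma \ref{thin}, the union
$F$ of the $F_i$ is properly embedded in $M$. Choose a smooth
triangulation of $M$, with ordered vertices, in which $F$ is a
subcomplex. Restriction identifies $H^q(M,P;V)$ with the simplicial
cohomology group $H^q(M,F;V)$.

For any $t_i\ge 0$, the isotopy $h_t|F_i$, $0\le t\le t_i$, extends to
an ambient isotopy with compact support in $P_i$. Move $F$ and the
triangulation by these isotopies, with each $t_i$ large. We may then
assume that the $(q-1)$-simplices of $F$ have total volume less than
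$c\theta/2$.

Let $\si$ range over the $q$-simplices and $\tau$ over the
$(q-1)$-simplices of the triangulation. Given nonnegative integers
$a(\si)$ and $a(\tau)$, put
$$
A=\bigcup_\si\ \bigcup_{j\in\Z,\ j\ge a(\si)}\phi_j|\si|
\ \ \cup\ \ \bigcup_\tau\ \bigcup_{t\ge a(\tau)}\phi_t|\tau|.
$$
Take $a(\tau)=0$ for $\tau\subset F$. By Corollary \ref{sweep}, these
simplices contribute less than $\theta/2$ to $\Hq(A)$. The
contribution of each of the countably many remaining simplices tends
to zero as its integer grows. So we can arrange that $\Hq(A)<\theta$.

By (\ref{PT}), Proposition \ref{small} and the exact sequence of the
triple $(M,A\cup T,T)$, every class in $H^q(M,P;V)$ comes from
$H^q(M,A\cup T;V)$. It is thus represented by an equivariant cocycle
$\alpha:C_q(\HH^n)\to V$ vanishing on all simplices in
$\tilde A\cup\tilde T$. Lift the flow and the triangulation to
$\HH^n$, and define an equivariant simplicial $(q-1)$-cochain by
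$$
\beta(\tau)=-\sum_{j=0}^\infty\alpha(\phi_j\pr_1\tau).
$$
The terms with $j\ge a(\tau)$ vanish. Hence the sum is finite, and
$\beta$ is zero on $\tilde F$. For a $q$-simplex $\si$, formula
(\ref{prism}) and the cocycle condition give
$$
\beta(\partial\si)=\sum_{j=0}^\infty
\bigl(\alpha(\phi_j\si)-\alpha(\phi_{j+1}\si)\bigr)=\alpha(\si),
$$
because $\alpha(\phi_j\si)=0$ for $j\ge a(\si)$. Therefore $\alpha$
restricts to a simplicial coboundary of $(M,F)$, and its class is
zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{free}]
A Kleinian group isomorphic to $\Z^2$ has critical exponent $1$, so
$\Pi$ is empty. Theorem \ref{cd} gives $cd_\Z(\Ga)\le1$, and groups of
cohomological dimension at most one are free \cite{Stallings, Swan}.
\end{proof}

\end{document}
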